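\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LF}{L\mathbb{F}_\infty}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ind}{\mathscr{I}}
\newcommand{\Irr}{\mathscr{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}

\begin{document}
\title{The Jones Index Set of a Free Product of Non-separable Abelian von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

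\begin{abstract}
We prove that if $A_1,\dots,A_n$, for $2\leq n<\infty$, are diffuse abelian tracial von Neumann algebras, not all separable, then the finite indices of subfactors of $M=A_1*\cdots*A_n$ are exactly the squared norms of bipartite graphs, and each of them is attained by an irreducible subfactor. In particular, $M$ has no subfactor with index in $(4,4.026)$. This solves a problem of Boutonnet, Drimbe, Ioana and Popa, who expected every value allowed by Jones' theorem to occur. Their prediction does hold for the infinite free power $A^{*\infty}$. We also construct a separable II$_1$ factor with the same index set as $M$.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{index set} $\Ind(M)$ of a II$_1$ factor $M$ consists of the finite values of $[M:N]$, as $N$ ranges over the subfactors of $M$. The values attained by irreducible subfactors, those with $N'\cap M=\C$, form a subset $\Irr(M)$. Both invariants were introduced by Jones \cite{J83}, who proved that they lie in the \textit{Jones spectrum} $\{4\cos^2(\pi/k):k\geq3\}\cup[4,\infty)$. For example, $\Irr(\LF)$ is the whole Jones spectrum (\cite{R94}, \cite{SU02}, \cite{PS03}, building on \cite{P93}). By the recent isomorphism theorem for the free group factors \cite{OAI26}, the same is true for every $L\mathbb{F}_n$. At the other extreme, there are factors with $\Irr(M)=\{1\}$ \cite{V09}, and factors for which $\Irr(M)$ is a prescribed set of integers closed under taking divisors (\cite{DV11}; see also \cite{CL25}).

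A third kind of behavior has been predicted. Let $\E$ be the closure of the set of norms of finite connected bipartite graphs with at least one edge, multiple edges being allowed. Then $\E^2=\{d^2:d\in\E\}$ is the set of squared norms of possibly infinite bipartite graphs. It agrees with the Jones spectrum on $[1,4]$ and on $[2+\sqrt5,\infty)$. Its intersection with $(4,2+\sqrt5)$ is countable, with least element $\|E_{10}\|^2=4.0264\ldots$ (\cite{CDG82}, \cite{Sh89}; see Appendix I in \cite{GHJ89}). Popa \cite{P21} conjectured that $\Irr(M)\subset\E^2$ when $M$ is hyperfinite, and more generally when $M$ is separable and has a Cartan subalgebra. He proved that the index of a weakly amenable extremal subfactor lies in $\E^2$.

We study these invariants for the free powers $A^{*n}$ of a non-separable abelian algebra, which were shown to be mutually non-isomorphic in \cite{BDIP23}. Section 4.2 of that paper poses the problem of calculating $\Irr(A^{*n})$ for $A$ purely non-separable, with the expectation that it is the whole Jones spectrum. We solve this problem. The expected answer is correct for $n=\infty$ and incorrect for every finite $n$.

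\begin{thrm}\label{thmA}
Let $A_1,\dots,A_n$, for $2\leq n<\infty$, be diffuse abelian tracial von Neumann algebras, not all separable, and let $M=A_1*\cdots*A_n$. Then
$$\Ind(M)=\Irr(M)=\E^2.$$
On the other hand, $\Irr(A^{*\infty})$ is the whole Jones spectrum for every diffuse abelian tracial von Neumann algebra $A$.
\end{thrm}

The starting point of the proof is the \textit{free reassembly} of Boschert, Davis and Hiatt \cite{BDH24}. They cut the algebras $A_i$ by projections, exchange the resulting corners using unitaries from the algebra these projections generate, and show that freeness survives. Their purpose was to find free complements for certain MASAs. We cut finely enough that the projections generate a free group factor, and use that factor to gather all the non-separable corners into a single algebra. Together with \cite{OAI26}, this gives the following.

\begin{thrm}\label{thmB}
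Let $M$ be as in Theorem \ref{thmA}. Let $A_ip_i$ be the largest purely non-separable direct summand of $A_i$, let $r=\sum_i\tau(p_i)$, and give $A=\bigoplus_iA_ip_i$ the normalized trace. Then the amplification $M^r$ is isomorphic to $A*\LF$.
\end{thrm}

Related rescaling formulas for $A^{*n}*L\mathbb{F}_s$ were obtained by Dykema and Zhao \cite{DZ25}. The two halves of $A*\LF$ now play opposite roles. The free group factor leaves room for a version of the constructions in \cite{P93}, \cite{PS03}, which turns any Markov extension of $A$ into an irreducible subfactor. The algebra $A$ is rigid, and every finite index extension of $A*\LF$ restricts to a Markov extension of $A$. Such an extension is described by a compact family of graphs carrying a finite eigenmeasure, and we show that the possible eigenvalues are exactly the elements of $\E$.

Non-separability serves only as a source of rigidity, and it can be replaced by another one.

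\begin{thrm}\label{thmC}
There is a separable II$_1$ factor $M$ with $\Ind(M)=\Irr(M)=\E^2$.
\end{thrm}

We know of no earlier example of a II$_1$ factor with this index set. Our factors are far from hyperfinite, and we make no claim about Popa's conjecture itself. The theorem of \cite{OAI26} is used only for Theorem \ref{thmB} and, through it, for the inclusion $\E^2\subset\Irr(M)$ in Theorem \ref{thmA}. The gap above $4$ is independent of it (see Remark \ref{rem:independent}).

\section{Reassembly over a Free Group Factor}

All isomorphisms below preserve the given traces. Semifinite algebras are $\sigma$-finite and carry a fixed normal faithful semifinite trace $\Tr$. Freeness in a finite corner refers to the normalized trace.

Let $\N\subset\M$ be a unital inclusion with $\Tr$ semifinite on $\N$. Let $(p_j)_{j\in J}$ be a countable family of nonzero projections of finite trace in $\N$, not necessarily orthogonal or distinct. Let $B_j\subset p_j\M p_j$ be unital von Neumann subalgebras, and write $B_j^\circ$ for the kernel of the trace on $B_j$. A \textit{reduced word} is a product
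$$x_0b_1x_1\cdots b_kx_k,\qquad k\geq1,\quad x_l\in\N,\quad b_l\in B_{j_l}^\circ,$$
such that $\Tr(p_{j_l}x_lp_{j_l})=0$ whenever $j_l=j_{l+1}$. Put $\N_j=\N\vee\bigvee_{i\neq j}B_i$.

\begin{lemma}\label{lem:attach}
The following conditions are equivalent.
\begin{enumerate}
\item Every reduced word has trace $0$.
\item Each $B_j$ is free from $p_j\N p_j$, and the algebras $\N\vee B_j$ are free with amalgamation over $\N$.
\item Each $B_j$ is free from $p_j\N_jp_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $I\subset J$, let $W_I$ be the span of the reduced words with all $j_l\in I$. This is an $\N$-bimodule. If a word fails the trace condition at $x_l$, we subtract a multiple of $p_{j_l}$ from $x_l$ and center $b_lb_{l+1}$ in the remaining term. By induction on length, $\N+W_I$ is therefore a weakly dense $*$-subalgebra of $\N\vee\bigvee_{i\in I}B_i$.

Assume (1), so that $E_\N(W_I)=0$. An alternating product of elements of the spaces $W_{\{j\}}$ lies in $W_J$. So does an alternating product, of length at least two, of elements of $B_j^\circ$ and trace $0$ elements of $p_j(\N+W_{J\setminus\{j\}})p_j$. Freeness can be tested on weakly dense $*$-subalgebras, so (2) and (3) follow.

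Assume (2). By freeness and traciality, every element of $W_{\{j\}}$ has trace $0$, and hence has expectation $0$ onto $\N$. A reduced word is an alternating product of such elements, so (1) holds.

Assume (3), and take a reduced word with $j=j_1$. Each segment between consecutive letters from $B_j$, compressed by $p_j$, lies in $p_j\N_jp_j$. It has trace $0$, either by definition or by induction on length. Freeness and traciality then give (1).
\end{proof}

When these conditions hold and $\M=\N\vee\bigvee_jB_j$, we say that $\M$ is obtained from $\N$ by \textit{attaching} the algebras $B_j$ at the projections $p_j$. For factors $B_j$, this is essentially the free scaled product of \cite{D02}.

\begin{remark}\label{rem:rules}
We will use three consequences of Lemma \ref{lem:attach} repeatedly.

(i) By (1), the algebra $\M$ is determined up to isomorphism by $\N$, the $p_j$ and the $B_j$. If $\N$ is a factor, then $\M$ exists for any such data: amplify each $p_j\N p_j*B_j$, and take the free product over $\N$.

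(ii) By (3), we may attach a subfamily first, and then attach the other algebras to the result.

(iii) If every $p_j$ equals $p$, then $p\M p$ is the free product of $p\N p$ and the $B_j$. In general, by (ii) and (3), algebras attached at the same projection may be replaced by their free product, and conversely.
\end{remark}

Next we state the reassembly principle in the form we need.

\begin{lemma}\label{lem:reassembly}
Suppose $\M$ is obtained from $\N$ by attaching the $B_j$ at the $p_j$.
\begin{enumerate}
\item[(a)] If $v_j\in\N$ and $v_j^*v_j=p_j$, then $\M$ is also obtained from $\N$ by attaching $v_jB_jv_j^*$ at $v_jv_j^*$.
\item[(b)] Let $C_j$ be a unital atomic subalgebra of the center of $B_j$, and let $\widetilde\N=\N\vee\bigvee_jC_j$. Then $\widetilde\N$ is obtained from $\N$ by attaching the $C_j$. Moreover, $\M$ is obtained from $\widetilde\N$ by attaching $B_jq$ at $q$, for all $j$ and all minimal projections $q\in C_j$.
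\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the two families generate the same algebra with $\N$ and have the same reduced words. The first assertion of (b) is immediate from Lemma \ref{lem:attach}(1). For the second, fix $j$ and $q$, and put $Q=p_j\N_jp_j$ and $D=\C q\oplus B_j(p_j-q)$. The algebra generated by $\widetilde\N$ and all the pieces other than $B_jq$ is $\N_j\vee D$. Its corner at $q$ is $q(Q*D)q$. Now
$$p_j\M p_j=Q*B_j=(Q*D)*_DB_j,$$
and $E_D$ vanishes on the trace $0$ elements of $q\M q$. Hence $B_jq$ is free from $q(Q*D)q$, which is condition (3) of Lemma \ref{lem:attach}.
\end{proof}

With $\N=\C$ and two-dimensional $C_1,C_2$, step (b) followed by step (a) is the exchange of corners in \cite{BDH24}. A similar manipulation for free products of factors appears in the proof of Lemma 1.1 in \cite{DR00}.

The next lemma is a relative form of Shlyakhtenko's compression formula \cite{S98}.

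\begin{lemma}\label{lem:anywhere}
Let $\N$ be a type II factor, and suppose $\M$ is obtained from $\N$ by attaching a nonempty countable family of copies of $\LF$. Then for any nonzero finite projection $q\in\N$, the algebra $\M$ is obtained from $\N$ by attaching one copy of $\LF$ at $q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:attach}(2) and Remark \ref{rem:rules}(iii), it suffices to show that attaching one copy at $p$ and attaching one copy at $q$ give isomorphic extensions of $\N$. By symmetry and Lemma \ref{lem:reassembly}(a), we may assume $q\leq p$. Writing $N=p\N p$, we must show that $q(N*\LF)q$ is generated by $qNq$ and a copy of $\LF$ free from it.

For a right Hilbert $N$-module $K$, give the $N$-bimodule $\overline K\otimes K$ the involution $\bar\xi\otimes\eta\mapsto\bar\eta\otimes\xi$. Let $\Phi(N,K)$ be the algebra generated by $N$ and the associated $N$-valued semicircular elements $s(\zeta)$, as in \cite{S99}. For $K=L^2(N)^{\oplus\infty}$ this is $N*\LF$. Choose finitely many partial isometries $v_i\in N$ with $v_iv_i^*\leq q$ and $\sum_iv_i^*v_i=1$. Then $q\Phi(N,K)q$ is generated by $qNq$ and the elements $v_is(\zeta)v_{i'}^*=s(v_i\zeta v_{i'}^*)$. Thus it equals $\Phi(qNq,Kq)$. Since $Kq\cong L^2(qNq)^{\oplus\infty}$ as a right $qNq$-module, the claim follows.
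\end{proof}

By a \textit{copy of $\F$} we mean a II$_\infty$ factor with a corner isomorphic to $\LF$. The fundamental group of $\LF$ is $\mathbb{R}_{>0}$ \cite{R92}, so any two copies of $\F$ are isomorphic, however their traces are normalized. Recall also from \cite{D93} that $C*\LF\cong\LF$ for every separable hyperfinite tracial algebra $C$.

\begin{lemma}\label{lem:absorb}
Attaching countably many separable abelian algebras to a copy of $\F$ produces a copy of $\F$.
\end{lemma}

\begin{proof}
Suppose $C_j$ is attached at $p_j\in\F$. Let $\mathcal G$ be obtained from $\F$ by attaching $\LF$ at each $p_j$. By Lemma \ref{lem:anywhere}, $\mathcal G$ is a copy of $\F$. So by Lemma \ref{lem:reassembly}(a), the algebra in question is isomorphic to the one obtained from $\mathcal G$ by attaching $C_j$ at $p_j$. By Remark \ref{rem:rules}, the latter is obtained from $\F$ by attaching $\LF*C_j\cong\LF$ at each $p_j$. It is therefore isomorphic to $\mathcal G$.
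\end{proof}

By Maharam's theorem \cite{M42}, an abelian tracial algebra $B$ is the direct sum of a separable algebra and countably many algebras $Bz_\kappa(B)$. Here $\kappa$ is an uncountable cardinal, and $Bz_\kappa(B)$ is \textit{homogeneous of type $\kappa$}: all its nonzero corners have $\|\cdot\|_2$-density character $\kappa$. Homogeneous algebras of the same type are isomorphic. In particular, $A\vt A_0\cong A$ whenever $A$ is diffuse abelian and $A_0$ is separable abelian.

\begin{thrm}\label{thm:masses}
Suppose $\M$ is obtained from a copy of $\F$ by attaching countably many abelian algebras $B_j$. Then $(\M,\Tr)$ is determined up to isomorphism by the numbers
$$r_\kappa=\sum_j\Tr(z_\kappa(B_j))\in[0,\infty],\qquad\kappa>\aleph_0.$$
\end{thrm}

\begin{proof}
By Lemmas \ref{lem:reassembly}(b) and \ref{lem:absorb}, we may cut each $B_j$ into countably many corners, at the cost of replacing one copy of $\F$ by another. We may also absorb separable corners into the copy of $\F$. So we may assume each $B_j$ is homogeneous and non-separable.

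Consider two such systems with the same numbers $r_\kappa$. For each $\kappa$, the traces of the pieces of type $\kappa$ give two partitions of $[0,r_\kappa)$ into countably many intervals. Cut both systems according to a common refinement. The pieces now correspond bijectively, with matching types and traces, and so corresponding pieces are isomorphic. Identify the two copies of $\F$. Lemma \ref{lem:reassembly}(a) lets us move corresponding pieces to the same projection, and Remark \ref{rem:rules}(i) finishes the proof.
\end{proof}

\begin{cor}\label{cor:skeleton}
Let $A_1,A_2,\dots,A_n$, for $2\leq n\leq\infty$, be diffuse abelian tracial algebras with free product $M$. Then $M\vt B(\ell^2)$ is obtained from a copy of $\F$ by attaching abelian algebras, with $r_\kappa=\sum_i\tau(z_\kappa(A_i))$.
\end{cor}

\begin{proof}
The algebra $M\vt B(\ell^2)$ is obtained from $B(\ell^2)$ by attaching every $A_i$ at $e_{11}$. Apply Lemma \ref{lem:reassembly}(b), with $C_i\subset A_i$ generated by three orthogonal projections of trace $1/3$. By \cite{D93}, the free product of the $C_i$ is the interpolated free group factor $L\mathbb{F}_{2n/3}$. For finite $n$ we invoke \cite{OAI26}, which states that $L\mathbb{F}_s\cong\LF$ for all $s>1$. Thus $\widetilde\N$ is a copy of $\F$.
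\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Normalize the trace on $(A*\LF)\vt B(\ell^2)$ so that $1\otimes e_{11}$ has trace $r$. This algebra is obtained from a copy of $\F$ by attaching $A$, and it has the same numbers $r_\kappa$ as $M\vt B(\ell^2)$. Apply Theorem \ref{thm:masses} and compare corners of trace $r$.
\end{proof}

\section{Markov Inclusions and Subfactors of $B*\LF$}

Let $B\subset P$ be tracial von Neumann algebras. A \textit{basis} of $P$ over $B$ is a family $(m_i)$ in $P$ with $\sum_im_ie_Bm_i^*=1$, where $e_B$ is the Jones projection. We call the inclusion \textit{$\lambda$-Markov} if it has a basis with $\sum_im_im_i^*=\lambda1$. For II$_1$ factors, this just means $[P:B]=\lambda$.

We use the following standard facts about a $\lambda$-Markov inclusion (see \cite{PP86}, and Sections 2.4--2.6 in \cite{P21}, where $\lambda$ denotes the reciprocal). The sum $\sum_im_im_i^*$ does not depend on the basis, and the basis can be chosen orthonormal. We have $E_B(x)\geq\lambda^{-1}x$ for $x\geq0$. Iterating the basic construction gives a tower of tracial $\lambda$-Markov inclusions
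$$B=P_0\subset P=P_1\subset P_2\subset\cdots,\qquad P_{i+1}=\langle P_i,e_i\rangle.$$
The projection $e_i$ commutes with $P_{i-1}$ and has central support $1$ in $P_{i+1}$. Moreover,
$$e_iP_{i+1}e_i=P_{i-1}e_i,\qquad E_{P_i}(e_i)=\lambda^{-1},\qquad e_ie_{i\pm1}e_i=\lambda^{-1}e_i.$$

We first produce subfactors. The construction adapts those of \cite{P93}, \cite{PS03}. Since $B$ need not be a factor and we must identify the resulting algebra, we give the details.

\begin{lemma}\label{lem:construction}
Let $B\subset P$ be $\lambda$-Markov with $\lambda>1$, and let $L$ be a II$_1$ factor. There is a semifinite algebra $\B$ of infinite trace, and a projection $z_0\in\B$ of trace $1$ and central support $1$, with $z_0\B z_0=B$ and the following property. Attaching to $\B$ a suitable countable family of copies of $L$, one of them at $z_0$, gives a factor $\N$ with $\lambda\in\Irr(z_0\N z_0)$.
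\end{lemma}

\begin{proof}
Let $T_i\subset P_i$ be the finite-dimensional algebra generated by $1,e_1,\dots,e_{i-1}$, so that $T_0=T_1=\C$. Since $T_{i+1}$ is spanned by $T_i$ and $T_ie_iT_i$, we have $E_{P_i}(T_{i+1})=T_i$ and $e_iT_{i+1}e_i=T_{i-1}e_i$. For $k\geq0$, the element $v_k=\lambda^{1/2}e_{2k+1}e_{2k+2}\in T_{2k+3}$ is a partial isometry from $e_{2k+2}$ to $e_{2k+1}$. Define
$$\iota_k:P_{2k+1}\to P_{2k+3},\qquad\iota_k(x)=v_kxv_k^*.$$
This is a $*$-homomorphism that scales the trace by $\lambda^{-1}$, and $\iota_k(x)=xe_{2k+1}$ for $x\in P_{2k}$. It maps $P_{2k+1},P_{2k},T_{2k+1},T_{2k}$ onto the corners at $e_{2k+1}$ of $P_{2k+3},P_{2k+2},T_{2k+3},T_{2k+2}$, respectively.

Take inductive limits, using the trace $\lambda^k\tau$ at level $k$. We obtain semifinite algebras $\cS\subset\B\subset\cP$ and $\cS\subset\T\subset\cP$, and projections $z_k\in\cS$ increasing to $1$, with
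$$z_k\cP z_k=P_{2k+1},\quad z_k\B z_k=P_{2k},\quad z_k\T z_k=T_{2k+1},\quad z_k\cS z_k=T_{2k}.$$
Thus $\cS$ is a countable direct sum of type I factors, $z_0$ is minimal in $\cS$ and in $\T$, and $z_0$ has central support $1$ in $\B$. We have $E_\B(\T)=\cS$, and hence $E_\T(\B)=\cS$. Finally, for $x\in P_{2k+1}$,
$$\iota_k(x)=\lambda(e_{2k+1}e_{2k+2})(xe_{2k+1})\in T_{2k+3}P_{2k+2}.$$
So $\T\B$ spans a weakly dense subspace of $\cP$. Now define
$$\M=\cP*_\T(\T\vt L),\qquad\N=\B\vee L,\qquad N=z_0\N z_0,\qquad\widetilde N=z_0\M z_0.$$
We verify the required properties in three steps.

$(1)$ Choose one minimal projection $t_j$ in each factor summand of $\cS$, with $t_0=z_0$. Then $\N$ is generated by $\B$ and the algebras $Lt_j$. Trace $0$ elements of $Lt_j$ lie in the kernel of $E_\T$. For $x\in t_j\B t_{j'}$, we have $E_\T(x)\in t_j\cS t_{j'}$, which is zero if $j\neq j'$, or if $j=j'$ and $\Tr(x)=0$. By freeness over $\T$, every reduced word for $\B$ and the $Lt_j$ has expectation $0$ onto $\cP$. Therefore $\N$ is obtained from $\B$ by attaching the $Lt_j$. It also follows that $E_\cP(\N)=\B$, or equivalently that $E_\N$ restricts to $E_\B$ on $\cP$.

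$(2)$ As an $L$-bimodule, $L^2(\M)\ominus L^2(\T\vt L)$ is a multiple of the coarse bimodule, so it has no nonzero central vectors. If $x\in\N'\cap\M$, then each $xz_k$ is an $L$-central vector. Hence $x\in L'\cap(\T\vt L)=\T$, and so $xz_0\in\C z_0$. As $x$ commutes with $\B$, in which $z_0$ has central support $1$, we get $x\in\C$. Thus $\N$ is a factor and $N\subset\widetilde N$ is an irreducible inclusion of II$_1$ factors.

$(3)$ The weakly closed span of $\cP\N$ is invariant under left multiplication by $\cP$. It is invariant under left multiplication by $L$ as well, because $L\T\B=\T L\B$ and $\T\B$ is total in $\cP$. It therefore equals $\M$. Writing $1=\sum_iw_iz_0w_i^*$ with $w_i\in\B$, we see that $PN$ is total in $\widetilde N$. By step $(1)$, $E_N$ restricts to $E_B$ on $P$. So an orthonormal basis of $P$ over $B$ is one for $\widetilde N$ over $N$, and $[\widetilde N:N]=\lambda$.

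The downward basic construction now gives an irreducible subfactor of $N$ of index $\lambda$.
\end{proof}

\begin{cor}\label{cor:lower}
If $B$ has a $\lambda$-Markov extension, then $\lambda\in\Irr(B*\LF)$.
\end{cor}

\begin{proof}
We may assume $\lambda>1$. Take $L=\LF$ in Lemma \ref{lem:construction}. Attaching the copy at $z_0$ first gives a factor whose corner at $z_0$ is $B*\LF$. By Lemma \ref{lem:anywhere}, the other copies can be moved to $z_0$. Hence $z_0\N z_0\cong B*\LF$.
\end{proof}

For the converse, we use Popa's intertwining theorem \cite{P06} in the following form. If $Q\subset pMp$ and $B\subset M$, then $Q\prec_MB$ means that there are a normal $*$-homomorphism $\theta:Q\to M_k(B)$ and a nonzero partial isometry $v\in M_{1,k}(pM)$ with $xv=v\theta(x)$ for all $x\in Q$. We also need a well known property of free products (cf. Theorem 1.1 in \cite{IPP08}).

\begin{lemma}\label{lem:mixing}
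Let $M=M_1*M_2$, let $B$ be diffuse and tracial, and let $\theta:B\to M_k(M_1)$ and $\theta':B\to M_l(M_1)$ be normal $*$-homomorphisms. If $y\in\theta(1)M_{k,l}(M)\theta'(1)$ satisfies $\theta(b)y=y\theta'(b)$ for all $b\in B$, then $y$ has entries in $M_1$.
\end{lemma}

\begin{proof}
The matrix $y_0=y-E_{M_1}(y)$ satisfies the same relations. Its entries lie in $L^2(M)\ominus L^2(M_1)$, a multiple of the coarse $M_1$-bimodule. For unitaries $u_i\in B$ tending weakly to $0$, we get $\|y_0\|_2^2=\langle\theta(u_i)y_0\theta'(u_i)^*,y_0\rangle\to0$.
\end{proof}

The strategy of restricting a finite index bimodule to a rigid free factor comes from \cite{IPP08} and \cite{V09}.

\begin{thrm}\label{thm:restrict}
Let $B$ be a tracial von Neumann algebra with diffuse center, and let $M=B*\LF$. Assume that
\begin{equation}\tag{R}
\psi(B)\prec_MB\quad\text{for every nonzero normal $*$-homomorphism }\psi:B\to M.
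\end{equation}
Then $\Ind(M)=\Irr(M)$, and this is the set of all $\lambda$ such that $B$ has a $\lambda$-Markov extension.
\end{thrm}

\begin{proof}
By Corollary \ref{cor:lower}, it suffices to find a $\lambda$-Markov extension of $B$ for each $\lambda\in\Ind(M)$. The basic construction gives a II$_1$ factor $\widetilde M\supset M$ of index $\lambda$. Call a row $v\in M_{1,k}(\widetilde M)$ \textit{admissible} if $bv=v\theta(b)$ for all $b\in B$, for some normal $*$-homomorphism $\theta:B\to M_k(B)$. Let $Q$ be the span of the elements $v_ib$, where $v_i$ is an entry of an admissible row and $b\in B$. Then $B\subset Q$ and $BQ\subset Q$. If $v,w$ are admissible, so is the row $(v_iw_j)_{i,j}$, and hence $Q$ is an algebra. Let $K$ be its closure in $L^2(\widetilde M)$.

We claim that $QM$ is total in $L^2(\widetilde M)$. Its orthogonal complement $H$ is a $B$-$M$-bimodule of finite right $M$-dimension. Suppose $H\neq0$. As the center of $B$ is diffuse, it contains a projection $z$ with $0<\dim(zH)_M\leq1$. Then $zH\cong\psi(1)L^2(M)$, with $B$ acting through a normal $*$-homomorphism $\psi:B\to M$. By (R), there are a nonzero row $\xi$ with entries in $H$ and a normal $\theta:B\to M_k(B)$ such that $b\xi=\xi\theta(b)$. The operator $\xi\xi^*\in L^1(\widetilde M)$ commutes with $B$. Hence the rows $1_{[0,c]}(\xi\xi^*)\xi$ are bounded and admissible, and they converge to $\xi$ as $c\to\infty$. So the entries of $\xi$ lie in $K\cap H=0$, a contradiction.

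Next, if $v,w$ are admissible, then Lemma \ref{lem:mixing} applies to $E_M(v^*w)$. It follows that
$$E_M(y^*x)\in B\qquad\text{for all }x,y\in Q.$$
In particular $E_M(Q)=B$. Let $M^\circ=M\ominus B$. For $x,y\in Q$ and $a\in M^\circ$, we obtain
$$\langle xa,y\rangle=\tau(E_M(y^*x)a)=0,\qquad\langle xa,y^*\rangle=\tau(E_M(yx)a)=0.$$
By the claim and the first identity, $K$ is the orthogonal complement of $QM^\circ$. By the second identity, $Q^*\subset K$. Thus $K=K^*$.

The space $K$ is invariant under left and right multiplication by $Q$. Being self-adjoint, it is also invariant under left multiplication by $Q^*$. Hence the von Neumann algebra $P$ generated by $Q$ satisfies $L^2(P)=K$. We conclude that $E_M(P)=B$ and that $PM$ is total in $L^2(\widetilde M)$. An orthonormal basis $(m_i)$ of $L^2(P)$ over $B$ is then an orthonormal basis of $L^2(\widetilde M)$ over $M$. By \cite{PP86}, the $m_i$ are bounded and $\sum_im_im_i^*=\lambda$.
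\end{proof}

\section{Markov Extensions of Abelian Algebras}

In this section we determine when an abelian algebra has a $\lambda$-Markov extension. The graphs that arise may have norm smaller than $\lambda^{1/2}$, so the usual Perron--Frobenius argument does not apply. The following lemma replaces it.

\begin{lemma}\label{lem:growth}
Let $V$ be a nonempty compact Hausdorff space covered by clopen sets $V_1,\dots,V_h$, and let $g_i:V_i\to V_i$ be involutive homeomorphisms. For $f\in C(V)$, put $\Delta f(v)=\sum_{i:\,v\in V_i}f(g_iv)$. Suppose that $\mu$ is a finite Radon measure of full support and that $\mu(\Delta f)=d\,\mu(f)$ for all $f\in C(V)$. Then $d\in\E$.
\end{lemma}

\begin{proof}
For $v\in V$, consider the words $i_1\cdots i_n$ with $i_l\neq i_{l+1}$ for which $g_{i_n}\cdots g_{i_1}v$ is defined. They form a tree $T_v$, rooted at the empty word, with degrees between $1$ and $h$. The number of walks of length $n$ from the root is $\Delta^n1(v)$. Let $T_v(R)$ be the ball of radius $R$ about the root. Each word has a clopen domain, so $T_v(R)$ is a locally constant function of $v$. Put
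$$\rho=\sup_{v\in V}\|T_v\|=\sup_{v\in V,\,R\geq1}\|T_v(R)\|\in\E.$$

We first show $\rho\leq d$. Fix $F=T_v(R)$, and a neighborhood $U$ of $v$ on which this ball is constant. By the Perron--Frobenius theorem, there is $c>0$ such that $F$ has at least $c\|F\|^{2n}$ walks of length $2n$ from the root, for all $n$. Hence
$$d^{2n}\mu(V)=\mu(\Delta^{2n}1)\geq c\,\mu(U)\|F\|^{2n}.$$
Since $\mu(U)>0$, this gives $\|F\|\leq d$.

Shearer \cite{Sh89} proved that every $d\geq\sqrt{2+\sqrt5}$ is a limit of norms of finite trees. So we may assume $d^2<2+\sqrt5$. Let $Y_k$ be the path on $2k+1$ vertices with one extra leaf attached to its midpoint. The norms $\|Y_k\|$ increase to $d_*=\sqrt{2+\sqrt5}$. Indeed, write $d_*=q+q^{-1}$ with $0<q<1$. Then the limiting tree has a positive $\ell^2$-eigenvector for $d_*$, equal to $q^{|j|}$ along the line and to $1/d_*$ at the leaf.

Fix $k$ with $\|Y_k\|>d$. No $T_v$ contains a copy of $Y_k$. Consequently, on any geodesic $v_0,\dots,v_n$ in $T_v$, the vertices $v_i$ with $k\leq i\leq n-k$ have degree $2$. A geodesic from the root is thus determined by its first $k$ and last $k$ steps, and $T_v(n)$ has at most $(n+1)h^{2k}$ vertices. By Cauchy--Schwarz,
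$$\Delta^n1(v)\leq\|T_v\|^n\,|T_v(n)|^{1/2}\leq\rho^n(n+1)^{1/2}h^k.$$
Integrating against $\mu$ gives $d^n\leq\rho^n(n+1)^{1/2}h^k$ for all $n$. Hence $d=\rho\in\E$.
\end{proof}

To extract such a system from an inclusion, we need a standard decomposition.

\begin{lemma}\label{lem:sheets}
Let $A\subset D$ be abelian tracial algebras with $E_A(x)\geq c^{-1}x$ for all $x\in D_+$. Then there is a finite partition of unity $(q_i)$ in $D$ with $Dq_i=Aq_i$.
\end{lemma}

\begin{proof}
For a projection $q\in D$, let $\sigma(q)\in A$ be the support of $E_A(q)$. The inequality $E_A(q)\geq c^{-1}q$ implies $E_A(q)\geq c^{-1}\sigma(q)$. So at most $c$ orthogonal projections can have the same nonzero value of $\sigma$.

Given $q\neq0$, take a family of orthogonal subprojections of $q$ with a common nonzero value of $\sigma$, of the largest possible cardinality. Let $q'$ be one of them. Then $Dq'=Aq'$. Otherwise some $q''\leq q'$ has $\sigma(q'')\sigma(q'-q'')\neq0$, and cutting by this projection gives a larger family. By a maximality argument, we can even find $q'\leq q$ with $Dq'=Aq'$ and $\sigma(q')=\sigma(q)$.

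Apply this successively to $q=1,\ 1-q_1,\ 1-q_1-q_2,\dots$ to obtain $q_1,q_2,q_3,\dots$. The projections $\sigma(q_i)$ decrease, so at most $c$ of the $q_i$ are nonzero.
\end{proof}

\begin{thrm}\label{thm:abelian}
A diffuse abelian tracial von Neumann algebra $A$ has a $\lambda$-Markov extension if and only if $\lambda\in\E^2$.
\end{thrm}

\begin{proof}
Suppose first that $\lambda=\|\Gamma\|^2$ for a finite connected bipartite graph $\Gamma$ with vertex classes $X$ and $Y$. The inclusion $\C^X\subset\bigoplus_{y\in Y}M_{\deg y}(\C)$ with graph $\Gamma$ is $\lambda$-Markov for the Perron--Frobenius trace (\cite{J83}, Section 3.3). All degrees are at most $\lambda$, so the left ideal generated by a minimal projection $1_x\in\C^X$ has dimension at most $\lambda^2$. Choose a basis $(m_{x,i})_i$ of this ideal, orthonormal for the $\C^X$-valued inner product, and put $m_i=\sum_xm_{x,i}$. This is a basis for the inclusion with at most $\lambda^2$ elements, each of norm at most $\lambda^{1/2}$.

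For general $\lambda\in\E^2$, take finite graphs with $\|\Gamma_k\|^2\to\lambda$, and form the tracial ultraproduct $A_\omega\subset P_\omega$ of these inclusions. The uniform bounds give a finite basis $(m_i)$ with $\sum_im_im_i^*=\lambda$. Let $Q$ be the smallest von Neumann subalgebra of $P_\omega$ that contains the $m_i$ and is invariant under $E_{A_\omega}$. Then $Q$ is separable, $A_0=Q\cap A_\omega$ is abelian, and $A_0\subset Q$ is $\lambda$-Markov. Thus $A\cong A\vt A_0\subset A\vt Q$ is the required extension.

Conversely, let $A\subset P$ be $\lambda$-Markov. The algebra $\langle P,e_A\rangle$ is finite, and is of type I because its commutant is abelian. So its subalgebra $P$ is finite of type I. Let $Z$ be the center of $P$, let $Pz_n$ be its summand of type I$_n$, and choose a MASA $D\subset P$ containing $A$. By \cite{K84}, we can write $Pz_n=M_n(Zz_n)$ with $Dz_n$ the diagonal. If $z_n\neq0$, the projection $f\in Pz_n$ with all entries $1/n$ satisfies $\lambda^{-1}f\leq E_A(f)=E_A(z_n)/n\leq1/n$. Hence $n\leq\lambda$.

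Combining the diagonal projections with Lemma \ref{lem:sheets}, we obtain a finite partition of unity $q_1,\dots,q_h$ in $D$. Each $q_i$ lies under some $z_{n_i}$, and
$$q_iPq_i=Zq_i=Dq_i=Aq_i.$$
Let $a_i=E_A(q_i)$, which is invertible on its support $\sigma_i\in A$, and let $c_i\in Z$ be the central support of $q_i$. There is an isomorphism $\alpha_i:A\sigma_i\to Zc_i$ defined by $\alpha_i(a)q_i=aq_i$. Let $V$ be the Gelfand spectrum of $A\oplus Z$, and let $g_i$ be the involution of the clopen set $\sigma_i\oplus c_i$ induced by $\alpha_i$. These sets cover $V$, and the operator of Lemma \ref{lem:growth} is given by
$$\Delta a=\sum_i\alpha_i(a\sigma_i)\in Z\quad(a\in A),\qquad\Delta z=\sum_i\alpha_i^{-1}(zc_i)\in A\quad(z\in Z).$$
Define a faithful positive functional on $Z$ by $\nu(z)=\sum_n\tau(zz_n)/n$. Then $\nu(zc_i)=\tau(zq_i)$, and therefore
\begin{equation}\label{eq:first}
\nu(\Delta a)=\sum_i\tau(aq_i)=\tau(a).
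\end{equation}

Now choose partial isometries $w_{i,l}\in P$, for $1\leq l\leq n_i$, with initial projection $q_i$ and with orthogonal ranges summing to $c_i$. Put $m_{i,l}=w_{i,l}a_i^{-1/2}$. We have $Pq_i=\sum_lw_{i,l}A$. Also $E_A(q_iPq_{i'})=0$ for $i\neq i'$, since $E_A$ factors through $E_D$. Hence $(m_{i,l})$ is an orthonormal basis of $P$ over $A$, and $\sum_{i,l}m_{i,l}m_{i,l}^*=\lambda$. For $z\in Z$ this gives
\begin{equation}\label{eq:second}
\lambda\nu(z)=\sum_{i,l}\frac{1}{n_i}\tau(zm_{i,l}^*m_{i,l})=\sum_i\tau(zq_ia_i^{-1})=\sum_i\tau(\alpha_i^{-1}(zc_i))=\tau(\Delta z).
\end{equation}
Let $d=\lambda^{1/2}$ and $\mu(a\oplus z)=\tau(a)+d\,\nu(z)$. This functional is faithful, so it is a Radon measure of full support on $V$. Equations \eqref{eq:first} and \eqref{eq:second} say that $\mu\circ\Delta=d\mu$. By Lemma \ref{lem:growth}, $\lambda\in\E^2$.
\end{proof}

\section{The index sets of some concrete factors}

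We now verify condition (R) in two situations and prove the remaining theorems from the introduction. Note that $\Ind(M)$ and $\Irr(M)$ do not change when $M$ is amplified, since subfactors can be amplified along with it.

\begin{lemma}\label{lem:nonsep}
If $A$ is a purely non-separable abelian tracial algebra, then $\Ind(A*\LF)=\Irr(A*\LF)=\E^2$.
\end{lemma}

\begin{proof}
Theorem 3.1 in \cite{BDIP23} states that if $M=M_1*M_2$ and $Q\subset pMp$ has non-separable relative commutant, then $Q\prec_MM_1$ or $Q\prec_MM_2$. Apply this to $Q=\psi(A)$, where $\psi:A\to A*\LF$ is a nonzero normal $*$-homomorphism. The algebra $\psi(A)$ is abelian and purely non-separable, so it admits no nonzero normal $*$-homomorphism into the separable algebra $M_k(\LF)$. Hence $\psi(A)\prec A$, and (R) holds. The result follows from Theorems \ref{thm:restrict} and \ref{thm:abelian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
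The first assertion follows from Theorem \ref{thmB} and Lemma \ref{lem:nonsep}.

For the second, let $\lambda>1$ lie in the Jones spectrum. By \cite{J83}, there are hyperfinite II$_1$ factors $B\subset P$ of index $\lambda$. Apply Lemma \ref{lem:construction} with $L=\LF*A^{*\infty}$. By Remark \ref{rem:rules}(iii), each attached copy of $L$ can be regarded as one copy of $\LF$ and infinitely many copies of $A$, all attached at the same projection. Attach the copies of $\LF$ first. By Lemma \ref{lem:anywhere}, the result has a corner $B*\LF\cong\LF$, so it is a copy of $\F$. Thus $\N$ is obtained from a copy of $\F$ by attaching abelian algebras, with $r_\kappa=\infty$ if $z_\kappa(A)\neq0$ and $r_\kappa=0$ otherwise. By Corollary \ref{cor:skeleton}, the same is true of $A^{*\infty}\vt B(\ell^2)$. Theorem \ref{thm:masses} gives $z_0\N z_0\cong A^{*\infty}$, and so $\lambda\in\Irr(A^{*\infty})$.
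\end{proof}

\begin{remark}\label{rem:independent}
The inclusion $\Ind(M)\subset\E^2$ in Theorem \ref{thmA} does not require \cite{OAI26}. Since $L\mathbb{F}_{2n/3}*\LF\cong\LF$, the proof of Theorem \ref{thmB} shows without that result that $M*\LF$ is an amplification of $A*\LF$. If $\lambda\in\Ind(M)$, the basic construction is a $\lambda$-Markov extension of $M$. Corollary \ref{cor:lower} and Lemma \ref{lem:nonsep} then give $\lambda\in\Irr(M*\LF)=\E^2$.
\end{remark}

For the separable example, we use a theorem of Vaes \cite{V09}: there is a separable II$_1$ factor $S$ such that every $S$-bimodule with finite left and right dimension is a multiple of $L^2(S)$. Such a factor is non-amenable, because the hyperfinite II$_1$ factor has outer automorphisms. The following statement implies Theorem \ref{thmC}.

\begin{thrm}
Let $A=L^\infty[0,1]$, $B=A\vt S$ and $M=B*\LF$. Then $\Ind(M)=\Irr(M)=\E^2$.
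\end{thrm}

\begin{proof}
We first check (R). Write $M_1=B$ and $M_2=\LF$. Let $\psi:B\to M$ be a nonzero normal $*$-homomorphism, and put $p=\psi(1)$. By Theorem 4.2 in \cite{CH10}, if a subalgebra of $pMp$ has no amenable direct summand, then its relative commutant intertwines into $M_1$ or $M_2$. Applied to $\psi(S)$, this gives $\psi(A)\prec_MM_i$ for some $i$. Take a normal $\theta:A\to M_k(M_i)$ and a nonzero partial isometry $v\in M_{1,k}(pM)$ with $\psi(a)v=v\theta(a)$.

Let $Q=\psi(A)'\cap pMp$, which contains $vv^*$ and $\psi(B)$. The algebra $v^*Qv$ commutes with $\theta(A)$, so it lies in $M_k(M_i)$ by Lemma \ref{lem:mixing}. Hence $Q\prec_MM_i$, and so $\psi(B)\prec_MM_i$. As $Q$ contains $\psi(S)$ unitally, $v^*Qv$ is non-amenable. But diffuse subalgebras of a free group factor have amenable relative commutant \cite{O04}. This rules out $i=2$ and proves (R).

By Theorem \ref{thm:restrict}, it remains to show that $B$ has a $\lambda$-Markov extension exactly when $\lambda\in\E^2$. If $\lambda\in\E^2$, tensor the extension of $A$ from Theorem \ref{thm:abelian} with $S$.

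Conversely, let $B\subset P$ be $\lambda$-Markov. The $B$-bimodule $H=L^2(P)$ has left and right dimension $\lambda$. Let $D\subset B'\cap P_2$ be the abelian algebra generated by the left and right actions of $A$ on $H$. The expectation $E_B:P_2\to B$ maps $D$ onto the left copy of $A$, and satisfies $E_B(x)\geq\lambda^{-2}x$ for $x\geq0$. So Lemma \ref{lem:sheets} applies to the left copy of $A$ in $D$. Conjugating by the canonical involution of $H$ gives the same conclusion for the right copy. Refining the two partitions, we get projections $q_i\in D$ with sum $1$ such that each action of $A$ on $q_iH$ generates $Dq_i$.

Disintegrate $q_iH$ over $Dq_i$. Since $q_iH$ is a module of finite dimension over $A\vt S$ on each side, almost every fiber is a normal $S$-bimodule with finite left and right dimension. Each such fiber is a multiple of $L^2(S)$. Therefore $H$ is generated as an $S$-module by its $S$-central vectors, which form $L^2(S'\cap P)$. It follows that $P=(S'\cap P)\vt S$. An orthonormal basis of $S'\cap P$ over $A$ is then a basis of $P$ over $B$, so $A\subset S'\cap P$ is $\lambda$-Markov. By Theorem \ref{thm:abelian}, $\lambda\in\E^2$.
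\end{proof}

\begin{thebibliography}{BDIP23}

\bibitem[BDH24]{BDH24} N. Boschert, E. Davis, P. Hiatt, \textit{A class of freely complemented von Neumann subalgebras of $L\mathbb{F}_n$}, arXiv:2411.05136.

\bibitem[BDIP23]{BDIP23} R. Boutonnet, D. Drimbe, A. Ioana, S. Popa, \textit{Non-isomorphism of $A^{*n}$, $2\leq n\leq\infty$, for a non-separable abelian von Neumann algebra $A$}, Geom. Funct. Anal. 34 (2024); arXiv:2308.05671.

\bibitem[CH10]{CH10} I. Chifan, C. Houdayer, \textit{Bass--Serre rigidity results in von Neumann algebras}, Duke Math. J. 153 (2010).

\bibitem[CL25]{CL25} I. Chifan, J. Lim, \textit{Property (T) group factors whose Jones index set equals all positive integers}, arXiv:2511.04822.

\bibitem[CDG82]{CDG82} D. Cvetkovi\'c, M. Doob, I. Gutman, \textit{On graphs whose spectral radius does not exceed $(2+\sqrt5)^{1/2}$}, Ars Combin. 14 (1982).

\bibitem[DV11]{DV11} S. Deprez, S. Vaes, \textit{A classification of all finite index subfactors for a class of group-measure space II$_1$ factors}, J. Noncommut. Geom. 5 (2011).

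\bibitem[D93]{D93} K. Dykema, \textit{Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. 69 (1993).

\bibitem[D02]{D02} K. Dykema, \textit{Free subproducts and free scaled products of II$_1$-factors}, J. Funct. Anal. 194 (2002).

\bibitem[DR00]{DR00} K. Dykema, F. R\u adulescu, \textit{Compressions of free products of von Neumann algebras}, Math. Ann. 316 (2000).

\bibitem[DZ25]{DZ25} K. Dykema, J. Zhao, \textit{Free products and rescalings involving non-separable abelian von Neumann algebras}, arXiv:2502.08595.

\bibitem[GHJ89]{GHJ89} F. Goodman, P. de la Harpe, V. F. R. Jones, \textit{Coxeter graphs and towers of algebras}, MSRI Publ. 14, Springer, 1989.

\bibitem[IPP08]{IPP08} A. Ioana, J. Peterson, S. Popa, \textit{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. 200 (2008).

\bibitem[J83]{J83} V. F. R. Jones, \textit{Index for subfactors}, Invent. Math. 72 (1983).

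\bibitem[K84]{K84} R. V. Kadison, \textit{Diagonalizing matrices}, Amer. J. Math. 106 (1984).

\bibitem[M42]{M42} D. Maharam, \textit{On homogeneous measure algebras}, Proc. Nat. Acad. Sci. USA 28 (1942).

\bibitem[OAI26]{OAI26} OpenAI, \textit{An isomorphism of the free group factors}, preprint, September 2026, github.com/openai/math.

\bibitem[O04]{O04} N. Ozawa, \textit{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem[PP86]{PP86} M. Pimsner, S. Popa, \textit{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[P93]{P93} S. Popa, \textit{Markov traces on universal Jones algebras and subfactors of finite index}, Invent. Math. 111 (1993).

\bibitem[P06]{P06} S. Popa, \textit{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem[P21]{P21} S. Popa, \textit{$W^*$-representations of subfactors and restrictions on the Jones index}, arXiv:2112.15148.

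\bibitem[PS03]{PS03} S. Popa, D. Shlyakhtenko, \textit{Universal properties of $L(\mathbf{F}_\infty)$ in subfactor theory}, Acta Math. 191 (2003).

\bibitem[R92]{R92} F. R\u adulescu, \textit{The fundamental group of the von Neumann algebra of a free group with infinitely many generators is $\mathbb{R}_+\setminus\{0\}$}, J. Amer. Math. Soc. 5 (1992).

\bibitem[R94]{R94} F. R\u adulescu, \textit{Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index}, Invent. Math. 115 (1994).

\bibitem[Sh89]{Sh89} J. B. Shearer, \textit{On the distribution of the maximum eigenvalue of graphs}, Linear Algebra Appl. 114/115 (1989).

\bibitem[S98]{S98} D. Shlyakhtenko, \textit{Some applications of freeness with amalgamation}, J. Reine Angew. Math. 500 (1998).

\bibitem[S99]{S99} D. Shlyakhtenko, \textit{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

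\bibitem[SU02]{SU02} D. Shlyakhtenko, Y. Ueda, \textit{Irreducible subfactors of $L(\mathbb{F}_\infty)$ of index $\lambda>4$}, J. Reine Angew. Math. 548 (2002).

\bibitem[V09]{V09} S. Vaes, \textit{Factors of type II$_1$ without non-trivial finite index subfactors}, Trans. Amer. Math. Soc. 361 (2009).

\end{thebibliography}

\end{document}
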